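# Genealogy of the directed polymer on groups with rapid decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Derrida and Spohn predicted that the Gibbs measure of a directed polymer on a tree splits, at low temperature, into families with Poisson–Dirichlet weights. Mallein [Mal18] proved this for the branching random walk. We prove it for directed polymers on every group of exponential growth with the rapid decay property, in the whole low temperature phase. This class contains the non-elementary hyperbolic groups, their products with $\mathbb Z^d$ and the cocompact lattices of $\mathrm{SL}_3(\mathbb R)$. On these graphs two paths can separate and meet again, and the branching property is lost. We replace it by a bubble condition for fractional moments, proved without any small parameter.

## 1 Introduction

A directed polymer is a random walk whose law is tilted by a random space-time environment. Let $G$ be a finitely generated group with identity $o$, and $\mu$ a probability measure on $G$ with finite support $S$. A path is a sequence $(\gamma_t)$ such that $\gamma_{t-1}^{-1}\gamma_t\in S$. Given $\beta>0$ and i.i.d. random variables $(\omega(t,x),\,t\ge1,\,x\in G)$, a path of length $n$ started from $o$ has weight
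$$w(\gamma)=\prod_{t=1}^n\mu(\gamma_{t-1}^{-1}\gamma_t)\,e^{\beta\omega(t,\gamma_t)}.$$
We write $Z_n$ for the sum of these weights. Given $\omega$, the replicas $\gamma^1,\gamma^2,\dots$ are independent paths sampled from the Gibbs measure $w/Z_n$, and $\langle\cdot\rangle$ is the corresponding expectation. We record their genealogy through the last meeting times and the overlaps
$$\tau_{ij}=\max\{t\le n:\gamma^i_t=\gamma^j_t\}\quad\text{and}\quad R_{ij}=\frac1n\sum_{t=1}^n\mathbf 1_{\{\gamma_t^i=\gamma_t^j\}}.$$

We assume that the walk reaches exponentially many sites:
$$\lim_{n\to\infty}|S^n|^{1/n}>1.\tag{1.1}$$
We also assume that $G$ has the rapid decay property. Writing $f*h(y)=\sum_xf(x)h(x^{-1}y)$, this means that there exist $C,\alpha>0$ such that
$$\|f*h\|_2\le C(1+r)^\alpha\|f\|_2\|h\|_2\quad\text{whenever $f$ is supported in the ball of radius $r$.}\tag{1.2}$$
This property holds for free groups [Haa79], hyperbolic groups [Jol90, dlH88], groups acting properly and cocompactly on CAT(0) cube complexes [CR05], mapping class groups [BM11] and cocompact lattices of $\mathrm{SL}_3(\mathbb R)$ [Laf00]. It also holds for $\mathbb Z^d$ and is stable under direct products [Jol90]. On any nonamenable group with this property, the simple random walk on any Cayley graph satisfies (1.1) and (1.2).

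Finally, we assume that
$$\lambda(u)=\log\mathbb E\big(e^{u\omega(1,o)}\big)<\infty\quad\text{for all }u\in\mathbb R,\tag{1.3}$$
$$\text{the law of $\omega(1,o)$ has a positive $C^1$ density on some non-empty open interval $I$.}\tag{1.4}$$
We will see that the free energy $F(\beta)=\lim\frac1n\log Z_n$ exists. The low temperature phase is the set of $\beta$ such that $F(\beta)<\lambda(\beta)$.

If $\mu$ is uniform on the $k\ge2$ generators of a free group, without their inverses, the paths form a tree. The model is then a branching random walk, and $\tau_{12}=nR_{12}$ is the generation of the most recent common ancestor. In this case the prediction of Derrida and Spohn [DS88] is a special case of a theorem of Mallein.

**Fact 1.1** (Theorem 4.3 in [Mal18]). *On the $k$-ary tree, assume that $\beta_c\lambda'(\beta_c)-\lambda(\beta_c)=\log k$ for some $\beta_c>0$. For all $\beta>\beta_c$,*
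$$\lim_{n\to\infty}\langle\delta_{R_{12}}\rangle=(1-\pi)\delta_0+\pi\delta_1\quad\text{in law},$$
*where $\pi=\sum_ip_i^2$ and $(p_i)$ has the Poisson–Dirichlet law with parameters $(\beta_c/\beta,0)$.*

This result is deduced from Madaule's convergence of the extremal process [Mad17]. Another route, through the identities of Ghirlanda and Guerra [GG98], was followed for Gaussian hierarchical and log-correlated fields in [BK04, AZ14, Jag16]. Both routes use an exact or approximate tree structure, and the free energy is explicit.

Much less is known when paths can meet again. On $\mathbb Z^d$, Bates and Chatterjee [BC20] proved that the endpoint distribution is asymptotically purely atomic at low temperature. Chatterjee [Cha19], and in greater generality Li, Sun, Wei and Zhang [LSWZ26], proved that $\langle R_{12}\rangle$ stays away from $0$. Cosco, Seroussi and Zeitouni [CSZ21] studied the phase transitions of polymers on general graphs. These works do not identify the limiting law of the overlap.

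In this article, we prove that the Derrida–Spohn picture holds under (1.1)–(1.4), at every point of the low temperature phase (Theorem 5.1). There are constants $m\in(0,1)$ and $q\in(0,1]$ with the following properties. Two replicas either meet for the last time at a time $o(n)$, or meet until a time $n-o(n)$ and have overlap $q+o(1)$. The second alternative groups the replicas into families, whose weights have the Poisson–Dirichlet law with parameters $(m,0)$. In particular,
$$\lim_{n\to\infty}\mathbb E\langle\delta_{R_{12}}\rangle=m\,\delta_0+(1-m)\,\delta_q.$$
We do not perturb the Hamiltonian, average over $n$, or exclude any value of $\beta$. We also obtain the differentiability of $F$, which is conjectured on $\mathbb Z^d$ in [Com17, Conjecture 6.1].

The proof starts from the fractional moments used by Comets and Vargas [CV06] to bound the free energy. We attach to them a spinal measure in the spirit of Lyons [Lyo97]. The main step is a bubble condition, similar to that of the self-avoiding walk [MS93]: a long piece of the spine has no competitor disjoint from it. We express it with an operator norm, as Hutchcroft [Hut19] does for percolation.

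To prove it, we glue two spines through a stretch of logarithmic length on which the partition function is polynomially large. Such a stretch is cheap for the spinal measure, and it beats the polynomial loss allowed by (1.2). Stretches of this kind appear in the work of Junk and Lacoin [JL24]. An argument reminiscent of Kesten's pattern theorem [Kes63] then shows that the spine cannot avoid them.

**Outline.** Section 2 introduces the spinal measures, and Section 3 proves the bubble condition. In Section 4 we deduce a law of large numbers along the spine and identify the free energy. The genealogy of the replicas is obtained in Section 5.

## 2 The spinal measures of the polymer

In this section, we define the exponent $m$ and the measures used in the rest of the article. The letters $c,C$ denote positive constants that do not depend on the lengths of the paths.

### 2.1 Fractional moments

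For $a\le b$, let $Z_{a,b}(x,y)$ be the total weight of the paths going from $x$ at time $a$ to $y$ at time $b$. It involves the environment at times $a+1,\dots,b$. We set $Z_n(y)=Z_{0,n}(o,y)$ and, for $\theta>0$,
$$\kappa_n^\theta(y)=\mathbb E\big(Z_n(y)^\theta\big),\qquad\psi_n(\theta)=\sum_y\kappa^\theta_n(y).$$
For $\theta\le1$ we have $\kappa^\theta_{n+k}\le\kappa^\theta_n*\kappa^\theta_k$, so we can define
$$\Psi(\theta)=\lim_{n\to\infty}\tfrac1n\log\psi_n(\theta)=\inf_{n\ge1}\tfrac1n\log\psi_n(\theta).$$

The functions $\frac1n\log\psi_n$ are convex and uniformly bounded on $(0,2]$. Hence $\Psi$ is convex and continuous on $(0,1]$, with $\Psi(1)=\lambda(\beta)$. Keeping one path for each endpoint and using (1.1), we get $\Psi(0+)>0$. We may therefore set
$$F^*=\min_{0<\theta\le1}\frac{\Psi(\theta)}\theta\quad\text{and}\quad m=\max\{\theta\in(0,1]:\Psi(\theta)=\theta F^*\}.\tag{2.1}$$

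Subtracting $F^*/\beta$ from the environment changes neither $m$ nor the Gibbs measure. In the remaining proofs, and in the statements of Sections 3 and 4.1, we normalize in this way. Then
$$\Psi\ge0,\qquad\Psi(m)=0,\qquad\Psi>0\text{ on }(m,1].\tag{2.2}$$

Let $\|f\|_*$ be the norm of the operator $h\mapsto f*h$ on $\ell^2(G)$. It is monotone on non-negative functions, and $\|f\|_2\le\|f\|_*\le\|f\|_1$. By (1.2), there is a function $D(n)=C(1+n)^\alpha\ge1$ such that $\|f\|_*\le D(n)\|f\|_2$ for $f$ supported in $S^n$.

**Lemma 2.1.** *For $\theta\in(0,1]$ and $n,k\ge0$,*
$$\psi_{n+k}(\theta)\ge D(n)^{-2}\psi_n(\theta)\psi_k(\theta)\quad\text{and}\quad e^{n\Psi(\theta)}\le\psi_n(\theta)\le D(n)^2e^{n\Psi(\theta)}.$$

*Proof.* Let $f,h\ge0$ be supported in $S^n$ and $S^k$. Each term $f(x)h(x^{-1}y)$ is at most $f*h(y)$, so
$$f^\theta*h^\theta\le(f*h)^{\theta/2}\,\big(f^{\theta/2}*h^{\theta/2}\big).$$
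We sum over $G$, then use the Cauchy–Schwarz inequality and (1.2). This gives
$$\|f^\theta\|_1\|h^\theta\|_1\le D(n)^2\,\|(f*h)^\theta\|_1.$$
Take $f=Z_n(\cdot)$, and $h(z)=Z_{0,k}(z^{-1},o)$ computed in an independent environment. For each $y$, the variable $f*h(y)$ has the law of $Z_{n+k}(y)$. Taking expectations proves the first inequality. Iterating it gives $\psi_{in}(\theta)\ge(D(n)^{-2}\psi_n(\theta))^i$, and we let $i\to\infty$. ∎

### 2.2 Spinal decomposition

A configuration of length $n$ consists of an environment on $\{1,\dots,n\}\times G$ and a path $\gamma$ of length $n$ started from $o$, called the spine. We write
$$Z[a,b]=Z_{a,b}(\gamma_a,\gamma_b).$$
For $\theta\in(0,1]$, we define a measure on configurations by
$$M^\theta_n(d\omega,\gamma)=w(\gamma)\,Z[0,n]^{\theta-1}\,\mathbb P(d\omega).$$
We have $M_n^\theta(\gamma_n=y)=\kappa_n^\theta(y)$, so $\widehat P^\theta_n=M^\theta_n/\psi_n(\theta)$ is a probability measure. The integral of $X$ over an event $E$ against a measure $Q$ is written $Q[X;E]$.

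The piece of a configuration between times $a$ and $b$ is the configuration with spine $(\gamma_a^{-1}\gamma_{a+t})_{t\le b-a}$ and environment $\omega(a+t,\gamma_ax)$. Given $0=t_0\le\dots\le t_r=n$, we identify a configuration with the list of its $r$ pieces. With this identification,
$$M_n^\theta=g^{1-\theta}\,\bigotimes_{i=1}^rM^\theta_{t_i-t_{i-1}},\qquad\text{where}\quad g=\frac{\prod_iZ[t_{i-1},t_i]}{Z[0,n]}\le1.\tag{2.3}$$
On a tree we have $g=1$, and (2.3) says that the spine is a random walk. In general, the difficulty is to bound $g$ from below.

Let $\widetilde Z_{a,b}(x,y)$ be the contribution to $Z_{a,b}(x,y)$ of the paths that avoid the spine at all times $a<t<b$.

**Lemma 2.2.** *Let $Q$ be a product of measures $\widehat P_{n_i}^{\theta_i}$, seen as a law on configurations. For all $\theta\in(0,1]$, $a<b$ and $x,y\in G$,*
$$Q\big[\widetilde Z_{a,b}(x,y)^\theta\,\big|\,\gamma\big]\le C\,\kappa^\theta_{b-a}(x^{-1}y).$$

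*Proof.* Let $\mathbb P^\gamma$ be the product measure obtained from $\mathbb P$ by tilting each variable $\omega(t,\gamma_t)$ by $e^{\beta\omega(t,\gamma_t)}$. Given $\gamma$, the law of $\omega$ under $Q$ has a non-increasing density with respect to $\mathbb P^\gamma$. By the Harris inequality, it is enough to bound the moment under $\mathbb P^\gamma$. The only tilted variable that can appear in $\widetilde Z_{a,b}(x,y)$ is $\omega(b,y)$. It factors out, and its tilt multiplies the moment by $e^{\lambda(\beta+\theta\beta)-\lambda(\beta)-\lambda(\theta\beta)}\le C$. ∎

## 3 The bubble condition

In this section we assume that $m<1$. We abbreviate $\psi_n=\psi_n(m)$, $M_n=M_n^m$ and $\widehat P_n=\widehat P_n^m$, and we set
$$r_n=\|\kappa_n^{m/2}\|_*.$$
This sequence is submultiplicative. Lemma 2.1 and Jensen's inequality give, for $u\le n$,
$$1\le\psi_n\le D(n)^2,\qquad\psi_{n-u}\le D(u)^2\psi_n,\qquad r_n\le D(n)\psi_n^{1/2}\le D(n)^2.\tag{3.1}$$
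Our aim is to replace the last bound by an exponential decay.

**Theorem 3.1.** *If $m<1$, then $r_n\le Ce^{-cn}$ for all $n$.*

We first bound the weight of the paths that bypass a junction between independent spines. Let $Q=\widehat P_n\otimes\widehat P_j^\theta\otimes\widehat P_k$, where $j=0$ is allowed. For $0\le u\le n$ and $0\le v\le k$, we set $a=n-u$, $b=n+j+v$ and, if $a<b$,
$$B_{u,v}=\frac{\widetilde Z_{a,b}(\gamma_a,\gamma_b)}{Z[a,n]\,Z[n+j,b]}.$$

**Lemma 3.2.** *We have $Q\big[B_{u,v}^{m/2}\big]\le C\,D(u)^2D(v)^2\,r_u\,r_v\,r_{u+j+v}$.*

*Proof.* The variable $B_{u,v}$ depends only on the piece between times $a$ and $b$. By (2.3) and (3.1), the law of this piece is at most $D(u)^2D(v)^2\,M_u\otimes\widehat P_j^\theta\otimes M_v$. The denominator of $B_{u,v}^{m/2}$ turns $M_u$ and $M_v$ into $M_u^{m/2}$ and $M_v^{m/2}$. We condition on the spine and apply Lemma 2.2, which gives
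$$Q\big[B_{u,v}^{m/2}\big]\le CD(u)^2D(v)^2\,\sup_{z\in G}\sum_{x,y}\kappa_u^{m/2}(x)\,\kappa_v^{m/2}(y)\,\kappa^{m/2}_{u+j+v}(xzy).$$
The sum is the scalar product of $\kappa_u^{m/2}*\delta_z*\kappa_v^{m/2}$ and $\kappa^{m/2}_{u+j+v}$. It is therefore at most $r_ur_vr_{u+j+v}$. ∎

At this stage, we only know that this bound is polynomial. The next lemma compensates for the polynomial by inserting a short piece of large weight. We fix $K=(20\alpha+6)/m$.

**Lemma 3.3.** *For every $\varepsilon>0$, there exists $A>0$ such that the following holds for all large integers $L$. Set $j=\lceil A\log L\rceil$, and let $J$ be the set of configurations of length $j$ such that $Z[0,j]\ge L^K$. Then for all $1\le n,k\le L$ and all events $E,E'$,*
$$M_{n+j+k}(E\times J\times E')\ge L^{-\varepsilon}\,\psi_n\psi_k\,\big(\widehat P_n(E)\,\widehat P_k(E')\big)^{2/m}.$$

*Proof.* Choose $\eta\in(0,1/2)$ such that $\theta=m+\eta<1$ and $\Psi$ is differentiable at $\theta$. By convexity, $\eta$ can be taken arbitrarily small. By (2.2), we have $s=\Psi'(\theta)>0$. We set $A=2K/s$, so that $L^{2K}\le e^{sj}\le e^sL^{2K}$. In this proof, constants may depend on $\eta$.

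We first describe the inserted piece. Consider the event
$$H=\big\{\,|\log Z[a,b]-s(b-a)|\le\eta sj\ \text{ for all }0\le a\le b\le j\,\big\},$$
which is contained in $J$. By (2.3) and Lemma 2.1, for $|u|$ small,
$$\widehat P_j^\theta\big[Z[a,b]^u\big]\le\frac{\psi_a(\theta)\,\psi_{b-a}(\theta+u)\,\psi_{j-b}(\theta)}{\psi_j(\theta)}\le D(j)^6e^{(b-a)(\Psi(\theta+u)-\Psi(\theta))}.$$
Since $\Psi(\theta+u)-\Psi(\theta)=su+o(u)$, the Chernoff bound and a union bound show that $\widehat P_j^\theta(H)\ge1/2$ for large $L$.

We now work under $Q=\widehat P_n\otimes\widehat P_j^\theta\otimes\widehat P_k$. We set $N=n+j+k$, let $g$ be the ratio in (2.3) for these three pieces, and still write $H$ for the event that the middle piece is in $H$. We claim that for large $L$,
$$Q\big[g^{-m/2};H\big]\le L^{3K\eta}.\tag{3.2}$$

Consider a path contributing to $Z[0,N]$. If it avoids the spine during $(n,n+j)$, we cut it at the meeting times that surround this interval. Otherwise, we cut it at its first and last meeting times $a\le b$ in $(n,n+j)$. On $H$ we have $Z[a,b]\le e^{2\eta sj}Z[n,n+j]$, and therefore
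$$g^{-1}\le L^{-K}\sum_{u=0}^n\sum_{v=0}^kB_{u,v}+e^{2\eta sj}\,UU',\tag{3.3}$$
where
$$U=\sum_{n<a<n+j}\ \sum_{z\in G}\frac{Z_{0,n}(o,\gamma_nz)}{Z[0,n]}\,\widetilde Z_{n,a}(\gamma_nz,\gamma_a),$$
$$U'=\sum_{n<b<n+j}\ \sum_{z\in G}\widetilde Z_{b,n+j}(\gamma_b,\gamma_{n+j}z)\,\frac{Z_{n+j,N}(\gamma_{n+j}z,\gamma_N)}{Z[n+j,N]}.$$
By Lemma 3.2 and (3.1), the moment of order $m/2$ of the first term of (3.3) is at most $CL^{-mK/2}L^2D(3L)^{10}\le C/L$.

In each term of $U$, the ratio depends on the first piece and the other factor on the middle piece, so they are independent. For every $z$,
$$\widehat P_n\left[\Big(\frac{Z_{0,n}(o,\gamma_nz)}{Z[0,n]}\Big)^m\right]=\frac1{\psi_n}\sum_{x\in S^n}\kappa_n^m(xz)\le1.$$
Using Lemma 2.2 and summing over $z$, we obtain $Q[U^m]\le C\sum_{i<j}\psi_i\le CjD(j)^2$. The same bound holds for $U'$, where the ratio has $m$th moment $\psi_k^{-1}\sum_{y\in S^k}\kappa_k^m(z^{-1}y)\le1$. By the Cauchy–Schwarz inequality, the moment of order $m/2$ of the second term of (3.3) is at most $CjD(j)^2L^{2K\eta}$. This proves (3.2).

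Finally, let $\mathcal E=E\times H\times E'$. Hölder's inequality and (3.2) give
$$Q[g^{1-m};\mathcal E]\ge Q(\mathcal E)^{\frac{2-m}m}\,Q[g^{-m/2};\mathcal E]^{-\frac{2-2m}m}\ge\big(Q(\mathcal E)\,L^{-3K\eta}\big)^{2/m}.$$
Moreover, $M_j=\psi_j(\theta)Z[0,j]^{-\eta}\widehat P_j^\theta\ge L^{-4K\eta}\widehat P_j^\theta$ on $H$. By (2.3),
$$M_N(\mathcal E)\ge\psi_n\psi_k\,L^{-(4+6/m)K\eta}\,\big(\tfrac12\widehat P_n(E)\widehat P_k(E')\big)^{2/m}.$$
The lemma follows on choosing $\eta$ such that $(4+6/m)K\eta<\varepsilon$. ∎

*Proof of Theorem 3.1.* We apply Lemma 3.3 twice. First take $n=k=L$, with no constraint on the outer pieces. This gives $\psi_{2L+j}\ge L^{-\varepsilon}\psi_L^2$. The exponent $\bar\alpha=\limsup\log\psi_n/\log n$, which belongs to $[0,2\alpha]$, thus satisfies $\bar\alpha\ge2\bar\alpha-\varepsilon$ for all $\varepsilon>0$. Hence
$$\psi_n=n^{o(1)}.\tag{3.4}$$

Now take $\varepsilon=1/2$, with the corresponding $j$ and $J$. Let $E_n$ be the set of configurations of length $n$ with no piece of length $j$ in $J$, and set $\nu_n=M_n(E_n)$. By (2.3), we have $\nu_{n+k}\le\nu_n\nu_k$.

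Suppose that $\nu_n\ge1/2$ for all $n\le L$. Consider the events $E_n\times J\times E_{L-n}$, where $n<L$ is a positive multiple of $j$. They are disjoint, because the piece in $J$ required at time $n$ is forbidden by $E_{n'}$ for $n'\ge n+j$. By Lemma 3.3 and (3.4), each has mass at least $L^{-1/2-o(1)}$. It follows that $\psi_{L+j}\ge L^{1/2-o(1)}$, which contradicts (3.4) if $L$ is large.

Consequently, for all large $L$ there is $n\le L$ with $\nu_n<1/2$. The integer $N=nL\le L^2$ then satisfies $\nu_N\le2^{-L}$.

Write $Z_N(y)=Z'(y)+Z''(y)$, where $Z'(y)$ is the contribution of the paths $\gamma$ such that $(\omega,\gamma)\in E_N$. Note that $\nu_N=\sum_y\mathbb E(Z'(y)Z_N(y)^{m-1})$. By the inequalities of Jensen and Hölder,
$$\sum_y\mathbb E\big(Z'(y)^{m/2}\big)^2\le\sum_y\mathbb E\big(Z'(y)^m\big)\le\nu_N^m\,\psi_N^{1-m}.$$
Every path contributing to $Z''$ has a piece in $J$. Summing over the starting time of this piece gives
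$$\mathbb E\big(Z''(\cdot)^{m/2}\big)\le\sum_{a=0}^{N-j}\kappa_a^{m/2}*\zeta*\kappa^{m/2}_{N-a-j},\qquad\zeta(z)=\mathbb E\big(Z_j(z)^{m/2}\mathbf 1_{\{Z_j(z)\ge L^K\}}\big).$$
We have $\|\zeta\|_1\le L^{-mK/2}\psi_j$. Combining these bounds with (3.1),
$$r_N\le D(L^2)^2\,2^{-mL/2}+L^2D(L^2)^4\,L^{-10\alpha-3}\,D(j)^2.$$
The right-hand side tends to $0$ as $L\to\infty$. Thus $r_N<1$ for some $N$, and submultiplicativity concludes the proof. ∎

Two spines can now be glued directly, at a bounded cost.

**Corollary 3.4.** *If $m<1$, then $\sup_{n,k}(\widehat P_n\otimes\widehat P_k)[g^{-m/2}]<\infty$ and $\sup_n\psi_n<\infty$.*

*Proof.* With $j=0$, we have $g^{-1}\le1+\sum_{u,v\ge1}B_{u,v}$. Lemma 3.2 and Theorem 3.1 give the first claim. By (2.3) and Jensen's inequality, it follows that $\psi_{n+k}\ge c\,\psi_n\psi_k$. As $\Psi(m)=0$, this forces $c\,\psi_n\le1$. ∎

## 4 The law of large numbers along the spine

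In this section, we show that additive functionals of the spine concentrate exponentially around deterministic values. We then use this to compute the free energy.

### 4.1 A pair of spines

We still assume that $m<1$. We add to each configuration a second path $\gamma'$ from $o$ to $\gamma_n$, chosen with probability $w(\gamma')/Z[0,n]$. We keep the notation $M_n$, $\widehat P_n$ for the extended measures.

A pair can be cut at its meeting times. On the event that $\gamma$ and $\gamma'$ meet at times $t_0,\dots,t_r$,
$$M_n=g^{2-m}\,\bigotimes_{i=1}^rM_{t_i-t_{i-1}}.\tag{4.1}$$
Since $\widetilde Z_{0,\ell}(o,\gamma_\ell)\le Z[0,\ell]$, Lemma 2.2 and Theorem 3.1 give, for some $c_1>0$,
$$M_\ell(\gamma_t\ne\gamma'_t\text{ for }0<t<\ell)\le M_\ell\left[\Big(\frac{\widetilde Z_{0,\ell}(o,\gamma_\ell)}{Z[0,\ell]}\Big)^{m/2}\right]\le Cr_\ell^2\le Ce^{-3c_1\ell}.\tag{4.2}$$
Corollary 3.4, Markov's inequality and (4.1) also give the following gluing property. For every $\eta>0$ there exists $\eta'>0$ such that, for all $n,k$ and all events $E,E'$,
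$$\widehat P_n(E)\ge\eta,\ \ \widehat P_k(E')\ge\eta\quad\Longrightarrow\quad\widehat P_{n+k}\big((E\times E')\cap\{g\ge\eta'\}\big)\ge\eta'.\tag{4.3}$$

As in Bowen's theorem on equilibrium states [Bow74], such a property prevents two phases from coexisting.

**Proposition 4.1.** *Let $Y_n$ be either $\log Z[0,n]$, or $\sum_{t=1}^n\phi(\omega(t,\gamma_t),\mathbf 1_{\{\gamma_t=\gamma'_t\}})$ with $\phi$ bounded and measurable. There exists $y\in\mathbb R$ such that for every $\delta>0$, there are $c,C>0$ with*
$$M_\ell\big(|Y_\ell-\ell y|>\delta n\big)\le Ce^{-cn}\quad\text{for all }\ell\le n.$$
*In the first case, $y=0$.*

*Proof.* We may assume that $|\phi|\le1$. For $|u|\le u_0=\min(c_1,m/2,1-m)$, set
$$z_n(u)=M_n\big[e^{uY_n}\big]\quad\text{and}\quad\bar z_n(u)=\max_{0\le a\le n}e^{-c_1(n-a)}z_a(u).$$
In the first case, $z_n(u)=\psi_n(m+u)$ is submultiplicative. In the second case, we cut the pair at the meeting times that surround $n$. By (4.1) and (4.2),
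$$z_{n+k}\le z_nz_k+C\sum_{a<n<b\le n+k}z_a\,e^{-2c_1(b-a)}\,z_{n+k-b}\le C\bar z_n\bar z_k.$$
In both cases we obtain $\bar z_{n+k}\le C_1\bar z_n\bar z_k$, with $C_1$ independent of $u$. The limit $\Pi(u)=\lim\frac1n\log\bar z_n(u)$ therefore exists, and
$$\bar z_n(u)\ge C_1^{-1}e^{n\Pi(u)}.\tag{4.4}$$
The function $\Pi$ is convex and $\Pi(0)=0$. Let $y_-\le y_+$ be its left and right derivatives at $0$. The Chernoff bound gives
$$M_\ell\big(Y_\ell\notin[\ell y_--\delta n,\ \ell y_++\delta n]\big)\le Ce^{-cn}\quad\text{for }\ell\le n,\tag{4.5}$$
with constants depending on $\delta$. It remains to prove that $y_-=y_+$.

We first show that $Y_n/n$ is close to $y_+$ with probability bounded from below. Fix $\delta>0$ and $x\ge1/\delta$. By (4.4) and convexity,
$$C_1^{-1}\le\sum_{i=0}^ne^{-c_1i}\,M_{n-i}\big[e^{x(Y_{n-i}/n-y_+)}\big].\tag{4.6}$$
By Jensen's inequality and the bound $z_\ell(u_0)\le C^\ell$, the numbers $z_\ell(2x/n)$ are bounded uniformly in $\ell\le n$ and $n$ large. We split each integral in (4.6) in three parts.

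- The region $Y_{n-i}/n>y_++1/x$ contributes $o(1)$ to the sum. This follows from (4.5), the Cauchy–Schwarz inequality and dominated convergence in $i$.
- The region $Y_{n-i}/n<y_+-\delta$ contributes at most $e^{-x\delta}(1-e^{-c_1})^{-1}\sup_\ell\psi_\ell$.
- On the remaining region, the integrand is at most $e$.

Taking $x$ large, we obtain
$$\liminf_{n\to\infty}\sum_{i=0}^ne^{-c_1i}\,M_{n-i}\big(|Y_{n-i}/n-y_+|\le\delta\big)\ge\frac1{2eC_1}.$$
The masses $\psi_\ell$ are bounded. Hence there are $i_0$ and $\eta>0$, independent of $\delta$, with the following property: for all large $n$, some $i\le i_0$ satisfies $\widehat P_{n-i}(|Y_{n-i}/n-y_+|\le\delta)\ge\eta$.

When two pairs are glued with $g\ge\eta'$, the functional $Y$ is additive up to $\log(1/\eta')$. We use (4.3) to append a piece of length $i$ on which $|Y_i|$ is bounded by a large constant. The same argument applies to $y_-$. We obtain $\eta_1>0$, independent of $\delta$, such that
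$$\liminf_{n\to\infty}\widehat P_n\big(|Y_n/n-y_\pm|\le2\delta\big)\ge\eta_1.$$
We apply (4.3) once more, at time $\lfloor tn\rfloor$. There exists $\eta_2>0$ such that for all $t\in(0,1)$ and $\delta>0$,
$$\liminf_{n\to\infty}\widehat P_n\big(|Y_n/n-ty_+-(1-t)y_-|\le3\delta\big)\ge\eta_2.$$
If $y_-<y_+$, we could choose more than $1/\eta_2$ values of $t$, and then $\delta$ so small that these events are disjoint. This is impossible, so $y_-=y_+$.

In the first case, $\Pi(u)\ge\Psi(m+u)\ge0=\Pi(0)$, and the common value is $0$. ∎

For a bounded measurable function $\chi$, let $\mathbf a(\chi)$ and $\mathbf q(\chi)$ be the constants associated by Proposition 4.1 with
$$\sum_{t=1}^n\chi(\omega(t,\gamma_t))\qquad\text{and}\qquad\sum_{t=1}^n\chi(\omega(t,\gamma_t))\mathbf 1_{\{\gamma_t=\gamma'_t\}}.$$
We set $q=\mathbf q(1)$.

Let $f$ be the density in (1.4). We fix a non-zero $C^1$ function $\chi_0\ge0$ with compact support in $I$. We set $\chi_1=-(\chi_0f)'/f$ on $I$, and $\chi_1=0$ elsewhere. This function is bounded, and for every $C^1$ function $V$,
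$$\mathbb E\big(\chi_1(\omega(1,o))\,V(\omega(1,o))\big)=\mathbb E\big(\chi_0(\omega(1,o))\,V'(\omega(1,o))\big).\tag{4.7}$$

**Lemma 4.2.** *We have $q>0$, $\mathbf q(\chi_0)>0$ and*
$$\mathbf a(\chi_1)=\beta\big(\mathbf a(\chi_0)-(1-m)\,\mathbf q(\chi_0)\big).\tag{4.8}$$
*Moreover, $q<1$ as soon as two distinct paths of the same length have the same endpoints.*

*Proof.* By (4.1), (4.2) and Corollary 3.4, the $\widehat P_n$-probability that $\gamma$ and $\gamma'$ do not meet during a given interval of length $\ell$ is at most $Ce^{-c\ell}$. Choosing $\ell$ large gives $q>0$.

Suppose that $\gamma_t=\gamma'_t$, and condition on the two paths and on all the other variables of the environment. The density of $\omega(t,\gamma_t)$ with respect to its original law is then proportional to $e^{2\beta x}(A+Be^{\beta x})^{m-2}$, for some $A\ge0$ and $B>0$. The logarithm of this function is $2\beta$-Lipschitz. The conditional mean of $\chi_0(\omega(t,\gamma_t))$ is thus bounded from below by a positive constant, and $\mathbf q(\chi_0)\ge cq>0$.

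The logarithmic derivative of $w(\gamma)Z[0,n]^{m-1}$ with respect to $\omega(t,\gamma_t)$ is
$$\beta\big(1-(1-m)\,\widehat P_n(\gamma'_t=\gamma_t\mid\omega,\gamma)\big).$$
We apply (4.7), average over $t$ and let $n\to\infty$. This yields (4.8).

Finally, fix two distinct paths of length $\ell$ with the same endpoints. By (4.3), applied twice, the pair follows them during $[t,t+\ell]$ with probability bounded from below, uniformly in $t$ and $n$. Hence $q<1$. ∎

### 4.2 The free energy

We now allow $m=1$. The upper bound in the next statement is that of Comets and Vargas [CV06].

**Proposition 4.3.** *The sequence $\frac1n\log Z_n$ converges a.s. and in $L^1$ to $F(\beta)=F^*$. In particular, $F(\beta)<\lambda(\beta)$ if and only if $m<1$.*

*Proof.* Recall that we normalized $F^*=0$. Set $X_n=\sum_yZ_n(y)^m\ge Z_n^m$. The mean $\psi_n$ of $X_n$ is bounded, by Corollary 3.4 if $m<1$, and because $\psi_n=1$ if $m=1$. Jensen's inequality gives $\limsup\frac1n\mathbb E\log Z_n\le0$.

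For the lower bound, fix $\delta>0$. We claim that with $\widehat P_n$-probability tending to $1$,
$$\max_{t\le n}Z[0,t]\le e^{\delta n}\quad\text{and}\quad Z_n\ge e^{-\delta n}.\tag{4.9}$$
If $m<1$, this follows from Proposition 4.1, (2.3) and the inequality $Z_n\ge Z[0,n]$.

If $m=1$, the pieces of length one are i.i.d. and $\log Z[a,b]$ is superadditive. Moreover, $\widehat P_n[\log Z[0,n]]=\psi_n'(1)\le0$, since $\psi_n(\theta)\ge1=\psi_n(1)$ for $\theta\le1$. Kingman's theorem gives the first part of (4.9). The second part holds because the environment has density $Z_n$ under $\widehat P_n$.

We decompose each path at its last meeting with the spine strictly before time $n$:
$$X_n\le\sum_{t=0}^{n-1}Z[0,t]^m\sum_y\widetilde Z_{t,n}(\gamma_t,y)^m.$$
By Lemma 2.2, each inner sum has $\widehat P_n$-mean at most $C\psi_{n-t}\le C$. The event $\{X_n\le e^{2\delta n},\,Z_n\ge e^{-\delta n}\}$ therefore has $\widehat P_n$-probability at least $1/2$ for large $n$. Under $\widehat P_n$, the environment has density $X_n/\psi_n\le X_n$. Hence
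$$\mathbb P(Z_n\ge e^{-\delta n})\ge\tfrac12e^{-2\delta n}.$$
As $\delta$ is arbitrary, the concentration inequality of Lemma A.1 gives $\frac1n\mathbb E\log Z_n\to0$, and then the a.s. and $L^1$ convergences. The last claim follows from (2.1) and $\Psi(1)=\lambda(\beta)$. ∎

*Remark 4.4.* The bound $\Psi\le\log\psi_1$ shows that $m<1$ as soon as $\beta\lambda'(\beta)-\lambda(\beta)>-\sum_x\mu(x)\log\mu(x)$. For a standard Gaussian environment, the low temperature phase thus contains all $\beta>\sqrt{2\log|S|}$.

## 5 The genealogy of the replicas

We can now state the main result of this article. Let $(p_k,k\ge1)$ have the Poisson–Dirichlet law with parameters $(m,0)$. Given $(p_k)$, let $N_1,N_2,\dots$ be i.i.d. integers with law $(p_k)$.

**Theorem 5.1.** *Assume (1.1)–(1.4), and let $\beta>0$ be such that $F(\beta)<\lambda(\beta)$. Then the exponent $m$ of (2.1) belongs to $(0,1)$, the constant $q$ belongs to $(0,1]$, and under the averaged law $\mathbb E\langle\cdot\rangle$,*
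$$\lim_{n\to\infty}\Big(\frac{\tau_{ij}}n,\,R_{ij}\Big)_{i\ne j}=\Big(\mathbf 1_{\{N_i=N_j\}},\ q\,\mathbf 1_{\{N_i=N_j\}}\Big)_{i\ne j}\quad\text{in law}.$$
*In particular, setting $\pi=\sum_kp_k^2$,*
$$\lim_{n\to\infty}\langle\delta_{R_{12}}\rangle=(1-\pi)\,\delta_0+\pi\,\delta_q\quad\text{in law}.$$
*Moreover, $q=1$ if and only if the paths form a tree.*

We first transfer the law of large numbers from the spine to the replicas. The second limit below says that two replicas meet at a constant rate until they separate for good.

**Lemma 5.2.** *Assume $m<1$. For every bounded measurable $\chi$, the following limits hold in probability under $\mathbb E\langle\cdot\rangle$:*
$$\frac1n\max_{t\le n}\Big|\sum_{s=1}^t\chi(\omega(s,\gamma_s^1))-\mathbf a(\chi)\,t\Big|\to0,$$
$$\frac1n\max_{t\le n}\Big|\sum_{s=1}^t\chi(\omega(s,\gamma_s^1))\mathbf 1_{\{\gamma_s^1=\gamma_s^2\}}-\mathbf q(\chi)\,(t\wedge\tau_{12})\Big|\to0.$$

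*Proof.* Fix $\ell\le n$ and $\varepsilon>0$, and set $\varrho(x)=\langle\mathbf 1_{\{\gamma^1_\ell=x\}}\rangle$. On the event $\{Z_n\ge e^{-\varepsilon n}\}$,
$$\varrho(x)^2\le\varrho(x)\le\varrho(x)^m\le e^{\varepsilon n}\,Z_\ell(x)^m\sum_yZ_{\ell,n}(x,y)^m.$$
The last sum is independent of the environment up to time $\ell$, and its mean is $\psi_{n-\ell}\le C$. Given that a replica is at $x$ at time $\ell$, its first $\ell$ steps have law $w/Z_\ell(x)$. Therefore, for any event $E$ concerning the environment and two paths up to time $\ell$,
$$\mathbb E\Big(\big\langle\mathbf 1_E\mathbf 1_{\{\gamma^1_\ell=\gamma^2_\ell\}}\big\rangle\,\mathbf 1_{\{Z_n\ge e^{-\varepsilon n}\}}\Big)\le Ce^{\varepsilon n}M_\ell(E).\tag{5.1}$$
If $E$ involves only one path, the same bound holds without the condition $\gamma_\ell^1=\gamma_\ell^2$.

Fix $\delta>0$. We apply these bounds to the events of Proposition 4.1, with $\varepsilon$ smaller than the constants $c$ found there, and we sum over $\ell$. Since $\mathbb P(Z_n\ge e^{-\varepsilon n})\to1$ by Proposition 4.3, the first limit follows.

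Write $O_t(\chi)$ for the sum in the second limit. With probability tending to $1$, every meeting time $\ell$ of $\gamma^1$ and $\gamma^2$ satisfies
$$|O_\ell(\chi)-\mathbf q(\chi)\ell|\le\delta n\quad\text{and}\quad|O_\ell(1)-q\ell|\le\delta n.$$
Since $O(1)$ increases by one from a meeting time to the next, consecutive meeting times differ by at most $(2\delta n+1)/q$. For any $t$, we have $O_t(\chi)=O_\ell(\chi)$, where $\ell$ is the last meeting time in $[0,t]$. This time $\ell$ is within $(2\delta n+1)/q$ of $t\wedge\tau_{12}$, which concludes the proof. ∎

We now compare two integrations by parts, one under the Gibbs measure and one under the spinal measure. This produces identities of Ghirlanda–Guerra type [GG98] in which the exponent $m$ appears explicitly. A non-Gaussian integration by parts is also used for polymers in [Cha19].

*Proof of Theorem 5.1.* Let $k\ge1$, and let $\varphi$ be a function of $\gamma^1,\dots,\gamma^k$ with $|\varphi|\le1$. We apply (4.7) to the variable $\omega(s,\gamma_s^1)$ and the function $\prod_{i\le k}w(\gamma^i)/Z_n^k$. This gives
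$$\mathbb E\big\langle\varphi\,\chi_1(\omega(s,\gamma^1_s))\big\rangle=\beta\,\mathbb E\Big\langle\varphi\,\chi_0(\omega(s,\gamma^1_s))\Big(1+\sum_{i=2}^k\mathbf 1_{\{\gamma^i_s=\gamma_s^1\}}-k\mathbf 1_{\{\gamma_s^{k+1}=\gamma_s^1\}}\Big)\Big\rangle.$$
We sum over $s\le t$ and use Lemma 5.2. We then substitute (4.8) and divide by $\beta\,\mathbf q(\chi_0)>0$. The function $\chi_0$ disappears, and we are left with
$$k\,\mathbb E\big\langle\varphi\,(t\wedge\tau_{1,k+1})\big\rangle=(1-m)\,t\,\mathbb E\langle\varphi\rangle+\sum_{i=2}^k\mathbb E\big\langle\varphi\,(t\wedge\tau_{1i})\big\rangle+o(n),\tag{5.2}$$
uniformly in $t\le n$ and $\varphi$.

Let $(T_{ij},R^\infty_{ij})$ be a subsequential limit in law of the array $(\tau_{ij}/n,R_{ij})$. By Lemma 5.2, we have $R_{ij}^\infty=qT_{ij}$ for $i\ne j$. Taking $k=1$ and $\varphi=1$ in (5.2) gives
$$\mathbb E(u\wedge T_{12})=(1-m)u\quad\text{for all }u\in[0,1].$$
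Hence $\mathbb P(T_{12}>u)=1-m$ for all $u\in[0,1)$, and $T_{12}\in\{0,1\}$ a.s.

We next check that the relation $T_{ij}=1$ is transitive. The array $R^\infty$ is positive semi-definite, and its law is invariant under finite permutations of the indices. By the Dovbysh–Sudakov theorem [Pan13, Theorem 1.7], its off-diagonal entries can be represented as $h_i\cdot h_j$, where the $h_i$ are i.i.d. samples from a random probability measure on a separable Hilbert space. By continuity, $h\cdot h'\in\{0,q\}$ for all $h,h'$ in the support of this measure, including $h=h'$. Thus $\|h\|^2\le q$ on the support, and $h\cdot h'=q$ forces $h=h'$. The array $T$ therefore defines an exchangeable random partition of $\mathbb N$.

We finally take $t=n$ in (5.2), with $\varphi$ a continuous function of $(\tau_{ij}/n)_{i,j\le k}$. In the limit,
$$\mathbb P\big(T_{1,k+1}=1\,\big|\,(T_{ij})_{i,j\le k}\big)=\frac{1-m+\sum_{i=2}^kT_{1i}}k.$$
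By exchangeability, $k+1$ joins a given block of size $b$ of the partition of $\{1,\dots,k\}$ with probability $(b-m)/k$. This rule determines the law of the partition. It is the Chinese restaurant process with parameters $(m,0)$, which has the law of the partition generated by $(N_i)$ [Pit06, Theorem 3.2]. All subsequential limits thus coincide.

The moments of the random measure $\langle\delta_{R_{12}}\rangle$ are expectations of functions of $R_{12},R_{34},\dots$, so its convergence follows. The claim on $q$ comes from Lemma 4.2, and from the fact that $\gamma=\gamma'$ on a tree. ∎

The same estimates exclude first order phase transitions.

**Corollary 5.3.** *Under (1.1)–(1.4), the free energy $F$ is differentiable on $(0,\infty)$. If the environment is standard Gaussian and $F(\beta)<\beta^2/2$, then $F'(\beta)=\beta\,(1-(1-m)q)$.*

*Proof.* The function $F$ is convex and $F\le\lambda$, so it is differentiable wherever $F=\lambda$. Suppose that $F(\beta)<\lambda(\beta)$ and fix $\delta>0$. Let $\chi(x)=x\mathbf 1_{\{|x|\le A\}}$. By (1.3) and a union bound, if $A$ is large, then with high probability every path satisfies $\sum_t|\omega(t,\gamma_t)-\chi(\omega(t,\gamma_t))|\le\delta n$.

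Set $\bar H=\sum_t\omega(t,\gamma^1_t)-n\,\mathbf a(\chi)$. By Proposition 4.1 and the one-path version of (5.1), there is $c>0$ such that $\langle\mathbf 1_{\{|\bar H|>2\delta n\}}\rangle\le e^{-2cn}$ with high probability. On this event,
$$\langle e^{u\bar H}\rangle\le e^{2\delta|u|n}+e^{-cn}\langle e^{2u\bar H}\rangle^{1/2}.$$
The continuous function $\Phi(u)=F(\beta+u)-F(\beta)-u\,\mathbf a(\chi)$ thus satisfies $\Phi(u)\le\max(2\delta|u|,\Phi(2u)/2-c)$. For small $u$ this gives $\Phi(u)\le2\delta|u|$. The one-sided derivatives of $F$ at $\beta$ therefore differ by at most $4\delta$, for every $\delta>0$.

In the Gaussian case, $\frac1n\partial_\beta\mathbb E\log Z_n=\beta(1-\mathbb E\langle R_{12}\rangle)$. We conclude by convexity and Theorem 5.1. ∎

Theorem 5.1 describes the genealogy at scale $n$. On a tree, [Mal18] also describes it at scale $1$, together with the extremal process, and we do not obtain this finer description. We also do not know how to remove (1.2), which is used only through Lemma 2.1 and in Section 3.

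**Conjecture 5.4.** *Theorem 5.1 holds for the simple random walk on every nonamenable Cayley graph, and the sequence $\min(\tau_{12},n-\tau_{12})$ is tight.*

## A A concentration inequality

The following estimate is due to Liu and Watbled [LW09] on $\mathbb Z^d$, and is stated for general graphs in [CSZ21]. We recall the argument.

**Lemma A.1.** *There exists $C>0$ such that $\mathbb E\big(e^{u(\log Z_n-\mathbb E\log Z_n)}\big)\le e^{Cu^2n}$ for $|u|\le1$. In particular, for $\varepsilon\in(0,1]$,*
$$\mathbb P\big(|\log Z_n-\mathbb E\log Z_n|\ge\varepsilon n\big)\le2e^{-c\varepsilon^2n}.$$

*Proof.* Let $\mathcal F_t$ be generated by the environment up to time $t$. Write $Z_n=Z_n^{(t)}e^{V_t}$, where $Z_n^{(t)}$ is computed with $\omega(t,\cdot)$ replaced by $0$. The $t$th martingale increment of $\log Z_n$ is $\Delta_t=\mathbb E(V_t|\mathcal F_t)-\mathbb E(V_t|\mathcal F_{t-1})$. The variable $e^{V_t}$ is a convex combination of the $e^{\beta\omega(t,x)}$, with coefficients that do not depend on $\omega(t,\cdot)$. By Jensen's inequality,
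$$\mathbb E\big(e^{\pm\Delta_t}\big|\mathcal F_{t-1}\big)\le\mathbb E\big(e^{V_t}\big|\mathcal F_{t-1}\big)\,\mathbb E\big(e^{-V_t}\big|\mathcal F_{t-1}\big)\le e^{\lambda(\beta)+\lambda(-\beta)}.$$
Since $e^{ux}\le1+ux+u^2e^{|x|}$ for $|u|\le1$, we get $\mathbb E(e^{u\Delta_t}|\mathcal F_{t-1})\le e^{Cu^2}$. The lemma follows by iterating and applying the Chernoff bound. ∎
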